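\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\Prob}{\mathbb P}\newcommand{\Exp}{\mathbb E}
\newcommand{\nats}{\mathbb N}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\An}{An}\DeclareMathOperator{\out}{out}

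\title{Optimal partition universality for graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $r$ and $\Delta\ge3$ we find a graph with $O(n^{2-2/\Delta})$ edges such that every $r$-colouring of its edges has a colour class containing all $n$-vertex graphs of maximum degree~$\Delta$. This is optimal up to the constant factor, and improves the best upper bound on the size-Ramsey numbers of these graphs by a power of~$n$. We also show that the random graph $G(N,CN^{-1/\theta})$ is likely to have the same property for bounded degree graphs with $N/C$ vertices and $2$-density at most~$\theta$. This gives the optimal bound $O(n^{2-1/D})$ for $D$-degenerate graphs of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

By Ramsey's theorem, any given graph $H$ appears in one colour when the edges of a large enough complete graph are coloured with $r$ colours. For sparse $H$ a complete graph is a wasteful host, and Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS} asked how few edges are enough. The \emph{size-Ramsey number} $\hat r_r(H)$ is the least number of edges in a graph all of whose $r$-edge-colourings contain a monochromatic copy of~$H$. We study the class $\cG(\Delta,n)$ of $n$-vertex graphs with maximum degree at most $\Delta$, for fixed $\Delta$ and~$r$.

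Some members of this class have size-Ramsey number $O(n)$, for example paths~\cite{Beck} and trees~\cite{FP}. R\"odl and Szemer\'edi~\cite{RS} showed that not all do. The best lower bound, due to Tikhomirov~\cite{Tik}, is $n\exp(\Omega(\sqrt{\log n}))$ for certain graphs of maximum degree three.

The first subquadratic upper bound for all $H\in\cG(\Delta,n)$ was $n^{2-1/\Delta+o(1)}$, by Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS}. For $\Delta=3$, Conlon, Nenadov and Truji\'c~\cite{CNT} obtained $O(n^{8/5})$, and Dragani\'c and Petrova~\cite{DP} obtained $n^{3/2+o(1)}$ for two colours. For $\Delta\ge4$, Allen and B\"ottcher~\cite{AB} proved the bound $n^{2-1/(\Delta-1)+o(1)}$. Very recently Campos, Dahia, Marciano and Mota~\cite{CDMM}, using a container theorem of Campos and Cheng~\cite{CC}, showed that
\begin{equation}\label{eq:record}
 \hat r_r(H)=O\Big(n^{2-\frac{2(\Delta-1)}{\Delta^2+\Delta-4}}\log^3n\Big)\qquad\text{for all }\Delta\ge3\,.
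\end{equation}

These proofs provide one host for the whole class. A graph is \emph{$r$-partition universal} for a class $\cG$ if in every $r$-colouring of its edges some colour class contains every member of $\cG$. Here there is a natural limit. Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski and Szemer\'edi~\cite{ACKRRS} showed that even for $r=1$ such a graph for $\cG(\Delta,n)$ has $\Omega(n^{2-2/\Delta})$ edges, and Alon and Capalbo~\cite{AC} matched this bound for $r=1$. Our first result says that further colours cost only a constant factor.

\begin{theorem}\label{thm:degree}
For all $r\in\nats$ and $\Delta\ge3$ there is $C$ such that for every $n$ some graph with at most $Cn$ vertices and at most $Cn^{2-2/\Delta}$ edges is $r$-partition universal for $\cG(\Delta,n)$.
\end{theorem}

So the minimum number of edges of such a graph is $\Theta(n^{2-2/\Delta})$. (For $\Delta=2$ this is known: all members of $\cG(2,n)$ lie in the square of a path, which has linear size-Ramsey number~\cite{HJKMR}.)

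\begin{corollary}\label{cor:size}
For $\Delta\ge3$, every $H\in\cG(\Delta,n)$ has $\hat r_r(H)=O(n^{2-2/\Delta})$.
\end{corollary}

This improves the exponent in~\eqref{eq:record} for every $\Delta$, for instance from $3/2$ to $4/3$ when $\Delta=3$ and from $13/8$ to $3/2$ when $\Delta=4$. We do not know whether Corollary~\ref{cor:size} is sharp. By~\cite{ACKRRS}, any improvement needs a host which depends on~$H$.

The host in Theorem~\ref{thm:degree} cannot be a binomial random graph. Let $m_2(H)$ be the maximum of $(e(H')-1)/(v(H')-2)$ over subgraphs $H'$ of $H$ with at least three vertices. R\"odl and Ruci\'nski~\cite{RR} proved that for a fixed $H$ containing a cycle, $N^{-1/m_2(H)}$ is the threshold for $G(N,p)$ to be Ramsey for $H$. Taking $H=K_{\Delta+1}$ shows that $G(N,p)$ needs $p=\Omega(N^{-2/(\Delta+2)})$, and it is shown in~\cite{CDMM} that this suffices for $\cG(\Delta,cN)$. The same paper extends the R\"odl--Ruci\'nski theorem to bounded degree graphs of linear size at the cost of a factor $\log^3N$ in $p$, and its authors suggest that this factor is not needed. Our second result confirms this.

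\begin{theorem}\label{thm:random}
For all $r,\Delta\in\nats$ there is $C$ such that the following holds for $\theta\ge1$ and $CN^{-1/\theta}\le p\le1$. With probability at least $1-\exp(-pN^2/C)$, the graph $G(N,p)$ is $r$-partition universal for the class of graphs $H$ with at most $N/C$ vertices, $\Delta(H)\le\Delta$ and $m_2(H)\le\theta$.
\end{theorem}

Let $\cG(D,\Delta,n)$ consist of the \emph{$D$-degenerate} members of $\cG(\Delta,n)$, that is, those in which every subgraph has a vertex of degree at most $D$. Deleting such vertices one by one shows that these graphs have $m_2\le D$.

\begin{corollary}\label{cor:degen}
For all $r,D,\Delta\in\nats$ there is $C$ such that $G(N,CN^{-1/D})$ is asymptotically almost surely $r$-partition universal for $\cG(D,\Delta,\lfloor N/C\rfloor)$.
\end{corollary}

Allen and B\"ottcher~\cite{AB} proved this for $p=N^{-1/D+\mu}$ with any fixed $\mu>0$, and~\cite{CDMM} gives $p=CN^{-1/D}\log^3N$. Allen, B\"ottcher and Liebenau~\cite{ABL} showed that a graph containing all of $\cG(D,2D+1,n)$ has $\Omega(n^{2-1/D})$ edges. Hence for $\Delta\ge2D+1$ the minimum number of edges of an $r$-partition universal graph for $\cG(D,\Delta,n)$ is $\Theta(n^{2-1/D})$.

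\subsection*{Organisation}
Section~\ref{sec:prelim} contains notation, standard tools and a partition of bounded degree graphs. In Section~\ref{sec:outline} we describe the strategy and state three main lemmas, from which we derive the theorems in Section~\ref{sec:main}. The lemmas are proved in Sections~\ref{sec:cont}, \ref{sec:place} and~\ref{sec:plant}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are natural. We identify a set of edges with the graph it spans, and regard colour classes as spanning subgraphs. A hypergraph is \emph{linear} if any two edges share at most one vertex. If $L$ is a family of objects which have vertex sets, then $V(L)$ is the union of these sets and $c(L)$ is the number of components of the hypergraph they form.

The random set $V_q$ contains each element of a finite set $V$ independently with probability $q$. The \emph{density} of $A\subseteq V$ is $|A|/|V|$. A \emph{dependency graph} for random variables $(\xi_f)_{f\in F}$ is a graph on $F$ such that $(\xi_f)_{f\in L}$ and $(\xi_f)_{f\in L'}$ are independent whenever $L$ and $L'$ are disjoint and not joined by an edge. We write $\xi(L)=\{\xi_f:f\in L\}$.

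\subsection{Probabilistic and Ramsey tools}
We use the following form of the local lemma (see~\cite{AS}).

\begin{lemma}\label{lem:LLL}
Consider finitely many events, each determined by a specified subset of a family of independent random variables. Suppose that for each event $E$, the probabilities of $E$ and of the events sharing a variable with $E$ sum to at most $\frac14$. Then with positive probability none of the events occurs.
\end{lemma}

We also need the product Ramsey theorem (see~\cite{GRS}).

\begin{theorem}\label{thm:product}
For all $r,k,m\in\nats$ and $a_1,\dots,a_m\ge0$ there is $M$ such that for every $r$-colouring of $\prod_j\binom{[M]}{a_j}$ there are $k$-sets $I_1,\dots,I_m\subseteq[M]$ with $\prod_j\binom{I_j}{a_j}$ monochromatic.
\end{theorem}

By repeated application, the same sets $I_j$ can be made to work for any fixed number of colourings, each with its own $a_1,\dots,a_m$. The next statement is a case of the partite lemma of Ne\v{s}et\v{r}il and R\"odl~\cite{NR}.

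\begin{lemma}\label{lem:partite}
Let $\cQ_0$ be a linear $R$-partite $R$-uniform hypergraph without isolated vertices, and let $r\in\nats$. There is another such hypergraph $\cQ$ in which every $r$-colouring of the edges has a monochromatic copy of $\cQ_0$ respecting the vertex classes.
\end{lemma}
\begin{proof}
Let $Q_1,\dots,Q_R$ be the classes of $\cQ_0$, and let $\cQ$ have classes $Q_1^m,\dots,Q_R^m$. Each word $(S_1,\dots,S_m)$ of edges of $\cQ_0$ gives an edge of $\cQ$, whose vertex in $Q_i^m$ lists the vertices of $S_1,\dots,S_m$ in $Q_i$. Two words differ in some coordinate, so $\cQ$ is linear. For large $m$, the Hales--Jewett theorem~\cite{GRS} says that every $r$-colouring of the words has a monochromatic combinatorial line, and such a line is a copy of~$\cQ_0$.
\end{proof}

\subsection{Partitions of graphs}
A \emph{decomposition} of a graph $H$ consists of vertex-disjoint induced subgraphs without isolated vertices, the \emph{clusters}, and a partition of the edges of each cluster into \emph{pieces}. Edges in no cluster are \emph{links}, and vertices in no cluster are \emph{free}. Links and pieces together are the \emph{parts}. For $U\subseteq V(H)$, let $\lambda(U)$ be the number of links inside $U$, and $U^*$ the set of vertices of $U$ which are not free. Given $\alpha,\eta>0$, a part $f$ and a set $L$ of parts, put
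\begin{align*}
 \omega(f)&=(1-\eta)v(f)-2+\alpha+\eta\,,\\
 \psi(L)&=|V(L)|-\eta|V(L)^*|-\eta\lambda(V(L))-\sum_{f\in L}\omega(f)\,.
\end{align*}
Roughly, $N^{\psi(L)}$ will be the expected number of copies of $L$ in our host. A single edge has $\omega=\alpha-\eta$. Writing $\psi(f)$ for $\psi(\{f\})$, a piece has $\psi(f)=2-\alpha-\eta$, and a link has $2-\alpha-2\eta\le\psi(f)\le2-\alpha$.

\begin{lemma}\label{lem:decomp}
Let $\Delta\ge3$, $\alpha=2/\Delta$, $0<\eta\le1/(20\Delta^2)$ and $\log N\ge\Delta$. Every graph $H$ with $\Delta(H)\le\Delta$ has a decomposition such that
\begin{enumerate}[label=(\alph*)]
\item\label{dec:cl} each cluster has at most $2\log N$ edges and meets at most $2\Delta$ links,
\item\label{dec:pc} each piece has at most $4/\eta$ vertices, and
\item\label{dec:psi} each non-empty set $L$ of parts has a member $g$ with
\[\psi(L)\ge\psi(g)+c(L)-1-2\Delta|L|/\log N\,.\]
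\end{enumerate}
\end{lemma}
\begin{proof}
We use a variant of the Dilworth truncation. Consider any family of disjoint non-empty edge sets of $H$. Call its members clusters and all other edges links. Let a link cost $\alpha$, and a cluster $P$ cost $v(P)-2+\alpha+\eta+e(P)/\log N$. Fix a family of minimum total cost. Replacing a cluster $P$ by links does not lower the cost, so
\begin{equation}\label{eq:dissolve}
 v(P)-2+\alpha+\eta+\frac{e(P)}{\log N}\le\alpha e(P)=v(P)-\frac1\Delta\sum_{u\in V(P)}\big(\Delta-\deg_P(u)\big)\,.
\end{equation}
This gives~\ref{dec:cl}, and shows that $P$ is not a star. If $u\in V(P)$ had $\deg_P(u)\le\Delta/2$, then turning the edges of $P$ at $u$ into links would lower the cost. Thus the clusters are vertex-disjoint, and each of their vertices meets at most $(\Delta-1)/2$ links. The clusters are induced, since absorbing a link inside $V(P)$ would lower the cost by $\alpha-1/\log N$.

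Partition each cluster into pieces so as to minimise the sum of $\omega$. Comparing a piece $f$ with its single edges gives $\omega(f)\le(\alpha-\eta)e(f)\le(1-\eta/\alpha)v(f)$. Since $1/\alpha\ge\frac32$, this implies~\ref{dec:pc}. Comparing a non-empty set $L'$ of pieces of one cluster with their union gives
\begin{equation}\label{eq:inner}
 (1-\eta)|V(L')|-\sum_{f\in L'}\omega(f)\ge2-\alpha-\eta\,.
\end{equation}

For~\ref{dec:psi}, suppose first that $c(L)=1$. Let $a$ be the number of clusters with a piece in $L$. Let $U$ consist of the vertices of these clusters and the $u_0$ free vertices of $V(L)$, and let $Z=V(L)\setminus U$. Set
\[\rho=u_0+(2-\alpha-\eta)a-\alpha\lambda(U)\,,\]
and let $\lambda'$ count the links inside $U$ but not inside $V(L)$. Each link inside $V(L)$ contributes at least $-\alpha$ to $\psi(L)$, and there are at most $\lambda(U)-\lambda'+\frac{\Delta-1}2|Z|$ of them. Each vertex of $Z$ contributes $1-\eta$. Using~\eqref{eq:inner} and $1-\eta-\alpha\frac{\Delta-1}2\ge\frac1{2\Delta}$, we get
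\begin{equation}\label{eq:psirho}
 \psi(L)\ge\rho+\alpha\lambda'+\frac{|Z|}{2\Delta}\,.
\end{equation}
By~\eqref{eq:dissolve} we have $\rho\ge|U|-\alpha e(H[U])\ge e(U,V(H)\setminus U)/\Delta$. So the number $\out(L)$ of links with exactly one end in $V(L)$ satisfies
\begin{equation}\label{eq:out}
 \out(L)\le\Delta\rho+\lambda'+\Delta|Z|\le2\Delta^2\psi(L)\,.
\end{equation}

If $|U|\le1$, then $L$ consists of links. Choose $g\in L$ containing $U$. The vertices of $V(L)$ outside $g$ lie in $Z$, and every link inside $V(L)$ other than $g$ meets one of them. So the same calculation gives $\psi(L)\ge\psi(g)$.

If $|U|\ge2$, then
\begin{equation}\label{eq:merge}
 \rho\ge2-\alpha-\eta-\lambda(U)/\log N\,.
\end{equation}
This is trivial if $H[U]$ has no edges. Otherwise it holds because making $E(H[U])$ a single cluster does not lower the cost. By~\ref{dec:cl} we have $2\lambda(U)\le\Delta u_0+2\Delta a\le2\Delta|L|$. If $a\ge1$, then~\ref{dec:psi} follows from~\eqref{eq:psirho} and~\eqref{eq:merge}, with $g$ any piece in $L$. If $a=0$, then $\rho$ and $2-\alpha$ are multiples of $1/\Delta$. So either $\rho\ge2-\alpha$, or~\eqref{eq:merge} forces $\lambda(U)/\log N\ge1/\Delta-\eta\ge\eta$. In both cases $\rho\ge2-\alpha-2\lambda(U)/\log N$, and~\ref{dec:psi} holds with any $g\in L$.

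Finally, let $L$ have components $L_1,\dots,L_c$. By~\eqref{eq:out},
\[\psi(L)\ge\psi(L_1)+\sum_{i\ge2}\big(\psi(L_i)-\eta\out(L_i)\big)\ge\psi(L_1)+0.9\sum_{i\ge2}\psi(L_i)\,.\]
The connected case gives $\psi(L_i)\ge1.3-2\Delta|L_i|/\log N$ for each $i$, and supplies $g\in L_1$ as required.
\end{proof}

\section{Proof strategy and main lemmas}\label{sec:outline}

Both theorems follow from Proposition~\ref{prop:gadget} below, which concerns random collections of bounded objects called gadgets. For Theorem~\ref{thm:random} a gadget is just an edge, and we explain this case first.

As in the proof of the random Ramsey theorem by Nenadov and Steger~\cite{NS}, containers reduce the problem to showing that a random subgraph $X$ of a suitable dense graph is $H$-free with very small probability. Suppose that it is not. We then add a random copy of $H$ to $X$ one edge at a time, always conditioning on the union being $H$-free. A switching argument shows that each step succeeds with conditional probability at least $\frac12$. This is absurd, because at the end the union contains $H$. There are no rounds of sprinkling in this argument, which is why no logarithm is lost.

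At $p=CN^{-2/\Delta}$, what stands in the way are subgraphs of $H$ with $O(\log N)$ vertices which send fewer than $2\Delta$ edges to the rest. These are the clusters of Lemma~\ref{lem:decomp}. A cluster of bounded size fits inside one gadget if we build the host from random complete multipartite graphs; Dragani\'c and Petrova~\cite{DP} used random cliques in a similar way. We cannot simply add larger gadgets for larger clusters, since these could receive a different colour. Instead each host vertex has boundedly many coordinates in a set of size $b=N^\eta$, and a gadget may only use vertices which agree in a specified coordinate. Hosts defined by coordinates go back to Alon and Capalbo~\cite{AC}. The restriction does not change the expected number of copies of a subgraph whose edges use independent coordinates. But if a whole cluster shares one coordinate, then we gain a factor $b$ for each of its independent cycles, and it is enough to put pieces of size $O(1/\eta)$ into gadgets.

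\subsection{Main lemmas and definitions}

\begin{setup}[points and gadgets]\label{setup}
Let $\cQ$ be a linear $R$-uniform hypergraph without isolated vertices, and let $t\in\nats$. Let $N,b\in\nats$ be such that $b^{\Delta(\cQ)}$ divides $N$ and is at most $N^{1/3}$. The vertices and edges of $\cQ$ are called \emph{slots}. The slots \emph{of} a vertex $s$ are $s$ itself and the edges containing it. Put $\Omega_S=[b]$ for each edge $S$, and $\Omega_s=[N/b^{\deg s}]$ for each vertex $s$. Let $V_s$ be the product of the sets $\Omega_j$ over the slots $j$ of $s$. We regard the $V_s$ as disjoint sets of $N$ \emph{points} each.

A \emph{gadget} of type $S\in E(\cQ)$ is a family $(y_{s,i})_{s\in S,i\in[t]}$ of points $y_{s,i}\in V_s$, not necessarily distinct, which all have the same $S$-coordinate. There are $b(N/b)^{tR}$ gadgets of each type. We write $\cY$ for the set of all gadgets.
\end{setup}

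We next describe the structures which we embed.

\begin{definition}[target]\label{def:target}
A \emph{$\Lambda$-bounded target} $\cF$ has a set of vertices $u$, each with a \emph{type} $\tau(u)\in V(\cQ)$ and a \emph{rank} $\rk(u)\in\{-\Lambda,\dots,\Lambda\}$. It also has a non-empty set $F$ of arrays, partitioned into \emph{groups}. An \emph{array} of type $S$ is a family of vertices $(u_{s,i})_{s\in S,i\in[t]}$ such that in each \emph{row} $u_{s,1},\dots,u_{s,t}$ all types are $s$ and the ranks strictly increase. We require the following.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} Each vertex lies in at least one and at most $\Lambda$ arrays.
\item\label{T2} All arrays in a group have the same type, and distinct groups of the same type are vertex-disjoint. Each group shares vertices with at most $\Lambda$ others. A vertex in more than one group has rank~$0$.
\item\label{T3} Some pairwise disjoint edges of $\cQ$ are designated as \emph{pinned}. A group whose type is not pinned consists of one array. A vertex of rank $0$ whose type lies in a pinned edge $S$ belongs to a group of type~$S$.
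\end{enumerate}
The target is \emph{$C$-small} if it has at most $N/C$ vertices and each group has at most $N/(Cb)$ vertices.
\end{definition}

The \emph{variables} of a vertex $u$ are the pairs $(u,j)$, where $j$ is a slot of $\tau(u)$. For each group, of type $S$ say, we identify the variables $(u,S)$ of all its vertices and call the resulting variable its \emph{label}. Labels of groups of pinned type are \emph{pinned}. A \emph{placement} $\phi$ gives each variable $(u,j)$ a value in $\Omega_j$. It thus maps each vertex $u$ to a point $\phi(u)\in V_{\tau(u)}$, and each array $f$ to a gadget $\phi(f)$. A placement which is injective on vertices is an \emph{embedding}.

\begin{definition}[volume, balanced]
For $L\subseteq F$, let $\vol(L)$ be the number of ways of giving values to the unpinned variables of the vertices in $V(L)$, and write $\vol(f)=\vol(\{f\})$. A $\Lambda$-bounded target is \emph{$q_0$-balanced} if $\vol(f)q_0\ge N$ for all $f\in F$, and every non-empty $L\subseteq F$ has a member $g$ with
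\begin{equation}\label{eq:balanced}
 \vol(L)\,q_0^{|L|}\ge\Lambda^{-|L|}N^{c(L)-1}\vol(g)\,q_0\,.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:gadget}
For all $\cQ,t,r,\Lambda$ there is $C$ such that the following holds in Setup~\ref{setup} whenever $0<Cq_0\le p\le1$. For each $\sigma\colon E(\cQ)\to[r]$, let $\cF_\sigma$ be a $\Lambda$-bounded, $C$-small, $q_0$-balanced target. Then with probability at least $1-\exp(-p|\cY|/C)$, for every $r$-colouring of $\cY_p$ there are $\sigma$ and an embedding of $\cF_\sigma$ which maps each array of each type $S$ to a gadget of $\cY_p$ with colour $\sigma(S)$.
\end{proposition}

The proof combines three lemmas. Let $\cI$ be a non-empty family of subsets of a finite set $V$ which is closed under taking subsets. We say that $U\subseteq V$ is \emph{$(\eps,q)$-stable} for $\cI$ if
\[\Prob(U_q\in\cI)\ge e^{-\eps q|B|}\,\Prob\big((U\setminus B)_q\in\cI\big)\qquad\text{for all }B\subseteq U\,.\]
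The first lemma is the hard-core container lemma of Campos and Samotij~\cite{CS}, with a short extra step which gives stability.

\begin{lemma}[containers]\label{lem:cont}
Let $\cI$ and $V$ be as above and $0<\eps,\delta,q\le\frac12$. There are sets $U(I_0)\subseteq V$, for $I_0\in\cI$, with the following properties. Each $I\in\cI$ has a subset $I_0$ with $|I_0|\le2q|V|/\delta$ and $I\subseteq U(I_0)$. Each $U(I_0)$ can be made $(\eps,q)$-stable by deleting at most $2\delta|V|/\eps$ elements.
\end{lemma}

The second lemma provides the random copy of the target. We say that $U\subseteq\cY\times[r]$ \emph{misses} a gadget $y$ if it contains no pair $(y,\chi)$.

\begin{lemma}[random placements]\label{lem:place}
For all $\cQ,t,r,\Lambda$ there are $\gamma\in(0,1)$ and $\kappa\in\nats$ such that for every $\zeta>0$ there are $K_0,C_0\ge1$ for which the following holds in Setup~\ref{setup}. If $U\subseteq\cY\times[r]$ misses at most $\gamma|\cY|$ gadgets, then there is $\sigma\colon E(\cQ)\to[r]$ such that every $\Lambda$-bounded $C_0$-small target has a random placement $\phi$ with these properties.
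\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The gadgets $(\phi(f))_{f\in F}$ have a dependency graph of maximum degree at most~$\kappa$.
\item\label{R2} $\Prob\big((\phi(f),\sigma(S))\notin U\big)\le\zeta$ for each array $f$ of each type $S$.
\item\label{R3} $\sum_{u'\ne u}\Prob\big(\phi(u)=\phi(u')\big)\le\zeta$ for each vertex $u$.
\item\label{R4} Each $\phi(f)$ takes at most $\vol(f)$ values. For $L\subseteq F$, each value of $(\phi(f))_{f\in L}$ has probability at most $K_0^{|L|}/\vol(L)$.
\end{enumerate}
\end{lemma}

The third lemma adds this copy to a conditioned random set.

\begin{lemma}[planting]\label{lem:plant}
Let $\kappa,K\ge1$, $\eps=2^{-2\kappa-10}K^{-2}$ and $0<q\le\frac12$. Let $\cW$ be a family of non-empty subsets of a finite set $V$, let $\cI$ be the family of subsets of $V$ containing no member of $\cW$, and let $U$ be $(\eps,q)$-stable for $\cI$. Let $(\xi_f)_{f\in F}$ be random elements of $V$ with a dependency graph of maximum degree at most $\kappa$. For $f,g\in F$, possibly equal, let $\cB_{f,g}=\cB_{g,f}$ be an event determined by $\xi_f$ and $\xi_g$. Call $L\subseteq F$ \emph{clean} if no $\cB_{f,g}$ with $f,g\in L$ occurs. Suppose that for some numbers $w_f$ the following hold.
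\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\sum_{g\in F}\Prob(\cB_{f,g})\le2^{-2\kappa-4}$ for each $f$.
\item\label{P2} Whenever $L$ is clean, the $\xi_f$ with $f\in L$ are distinct elements of $U$.
\item\label{P3} Each $\xi_f$ takes at most $w_f$ values, and $|F|\le\eps qw_f$.
\item\label{P4} Each non-empty $L\subseteq F$ has a member $g$ such that, for all $W\in\cW$ and $y\in V$,
\[\Prob\big(\xi_g=y\text{ and }\xi(L)\subseteq W\big)\le\frac K{w_g}(\eps q)^{|L|-1}\,.\]
\end{enumerate}
Then with positive probability $F$ is clean and $\xi(F)\in\cI$.
\end{lemma}

The switching in its proof comes from the minimal fragments of Park and Pham~\cite{PP}, in the conditioned form of~\cite[Lemma~3.3]{CC}. The surrounding induction is that of the local lemma, and a related induction is used in~\cite[Proposition~3.2]{CDMM}. The new point is that the random copy takes part in the conditioning. Its distant parts can then be treated as background, so that only connected fragments have to be counted.

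\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Proposition~\ref{prop:gadget}]
Take $\gamma$ and $\kappa$ from Lemma~\ref{lem:place}, and then $K_0$ and $C_0$ for $\zeta=2^{-2\kappa-4}/(1+tR\Lambda)$. Set
\[K=\Lambda^2K_0\,,\qquad\eps=2^{-2\kappa-10}K^{-2}\,,\qquad\delta=\frac{\eps\gamma}{4r}\,,\qquad q=\frac{Kq_0}\eps\,,\]
and let $C$ be large in terms of all these constants. Then $q\le Kp/(\eps C)\le\frac12$.

Let $V=\cY\times[r]$. Each $\sigma$ and each embedding $\phi$ of $\cF_\sigma$ give a subset of $V$, consisting of the pairs $(\phi(f),\sigma(S))$ for all arrays $f$, where $S$ is the type of $f$. Let $\cW$ be the family of these sets, and $\cI$ the family of sets containing none of them. Each $W\in\cW$ has at most $\Lambda N/C\le N$ members, and each point occurs in at most $\Lambda$ of them.

\begin{claim}\label{cl:miss}
Every $(\eps,q)$-stable set $U$ misses more than $\gamma|\cY|$ gadgets.
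\end{claim}
\begin{proof}
Suppose not. Take $\sigma$ and a random placement $\phi$ of $\cF_\sigma$ from Lemma~\ref{lem:place}. For an array $f$ of type $S$, let $\xi_f=(\phi(f),\sigma(S))$ and $w_f=\vol(f)$. Let $\cB_{f,g}$ be the event that some vertex of $f$ and a different vertex of $g$ have the same image, or that $f=g$ and $\xi_f\notin U$. We check the conditions of Lemma~\ref{lem:plant}. The dependency graph is given by~\ref{R1}. Condition~\ref{P1} follows from~\ref{R2}, \ref{R3} and~\ref{T1}, and~\ref{P2} is immediate. For~\ref{P3}, use~\ref{R4} and $|F|\le N\le q_0w_f$.

For~\ref{P4}, take $g\in L$ as in~\eqref{eq:balanced}. We count the possible values of $(\xi_f)_{f\in L}$ inside $W$ with $\xi_g=y$. There are at most $N$ choices for one array in each component of $L$ not containing $g$. The other arrays can be ordered so that each shares a vertex with an earlier one, and then each has at most $\Lambda$ choices. By~\ref{R4} and~\eqref{eq:balanced}, the probability in~\ref{P4} is at most
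\[\Lambda^{|L|}N^{c(L)-1}\frac{K_0^{|L|}}{\vol(L)}\le\frac{K^{|L|}q_0^{|L|-1}}{\vol(g)}=\frac K{w_g}(\eps q)^{|L|-1}\,.\]
So with positive probability $F$ is clean and $\xi(F)\in\cI$. But if $F$ is clean, then $\phi$ is an embedding and $\xi(F)\in\cW$, a contradiction.
\end{proof}

Apply Lemma~\ref{lem:cont}. As $2\delta|V|/\eps=\gamma|\cY|/2$, Claim~\ref{cl:miss} shows that each $U(I_0)$ misses more than $\gamma|\cY|/2$ gadgets. A colouring of $\cY_p$ which violates the proposition is a set $I\in\cI$. So there is $I_0$ of size at most $m_0=2qr|\cY|/\delta$ such that $\cY_p$ contains the $|I_0|$ distinct gadgets of $I_0$ and none of those missed by $U(I_0)$. Put $\mu=rp|\cY|$, so that $m_0/\mu\le2K/(\delta\eps C)$. For large $C$, the probability that such an $I_0$ exists is at most
\[\sum_{m\le m_0}\frac{\mu^m}{m!}\,e^{-\gamma p|\cY|/2}\le\Big(\frac{e\mu}{m_0}\Big)^{m_0}e^{-\gamma p|\cY|/2}\le e^{-p|\cY|/C}\,.\qedhere\]
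\end{proof}

If a coloured graph has no colour class containing all of $\cG$, then there are $H_1,\dots,H_r\in\cG$ such that no $H_\chi$ appears in colour $\chi$. In the next two proofs we fix such a list and finish with a union bound. Our hosts have more vertices than the $H_\chi$, so we may assume that each $H_\chi$ has an edge and ignore its isolated vertices.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Graphs of maximum degree $\Delta$ have $m_2\le\Delta$, so we may assume $\theta\le\Delta$. Let $\cQ$ have one vertex $s$ and one edge $S=\{s\}$. Take $t=2$, $b=1$, $\Lambda=\Delta+1$ and $q_0=N^{-1/\theta}$. Let $C_1$ be given by Proposition~\ref{prop:gadget} and let $C=8r\Delta C_1$. Gadgets are now ordered pairs from $[N]$. If $1-(1-p')^2=p$, then $p'\ge p/2$, and ignoring orientations and loops in $\cY_{p'}$ gives $G(N,p)$. A colouring of $G(N,p)$ induces one of $\cY_{p'}$, where loops are coloured arbitrarily.

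For $\sigma(S)=\chi$, we turn $H_\chi$ into a target. The ranks are given by a proper vertex colouring with $1,\dots,\Delta+1$, the arrays are the edges, all arrays form one group, and $S$ is pinned. Then $\vol(L)=N^{|V(L)|}$. Each component $L'$ of $L$ has $|L'|-1\le\theta(|V(L')|-2)$, and hence $\vol(L')q_0^{|L'|}\ge N^2q_0\ge N$. So the target is $q_0$-balanced. By Proposition~\ref{prop:gadget}, a fixed list is avoided by some colouring with probability at most $\exp(-pN^2/(2C_1))$.

It remains to count lists. We may assume that all graphs have $n=\lfloor N/C\rfloor$ vertices. A component with $v\ge2$ vertices has at most $v-1+(\theta-1)(v-2)$ edges, so each graph is a forest with at most $(\theta-1)n$ extra edges. Up to isomorphism there are at most $4^nn^{2(\theta-1)n}$ such graphs. The logarithm of this number is at most
\[2n\big(1+\Delta(1-1/\theta)\log N\big)\le2\Delta N^{2-1/\theta}\le\frac{pN^2}{4rC_1}\,.\]
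The total failure probability is therefore at most $\exp(-pN^2/(4C_1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
By Ramsey's theorem we may assume that $n$ is large. Let $\alpha=2/\Delta$ and $h=\Delta^2+2\Delta$, and choose $R$ so that every $r$-edge-colouring of $K_R$ has a monochromatic $K_h$.

\smallskip\noindent\emph{The host.}
We define a linear $R$-partite hypergraph $\cQ_0$. Its $i$th class contains vertices $(a,i)$ for $0\le a\le2\Delta+1$. For each $a\ge1$ it has the edge $S_a=\{(a,i):i\in[R]\}$. For each pair $(a,i),(a',i')$ with $i\ne i'$ which lies in none of these edges, it has a further edge consisting of this pair and $R-2$ new vertices, one in each remaining class. Let $\cQ$ be given by Lemma~\ref{lem:partite} for $\cQ_0$ and $r2^R$ colours. Only now do we set
\[\nu=\max\{20\Delta^2,3\Delta(\cQ)\}\,,\qquad\eta=1/\nu\,,\qquad k=4\nu\,.\]

By Theorem~\ref{thm:product} and the choice of $R$, there is $t\ge k$ with the following property. For every $r$-edge-colouring of the complete $R$-partite graph whose classes are copies of $[t]$, there are a colour $\chi$, an $h$-set $J\subseteq[R]$ and $k$-sets $I_1,\dots,I_R\subseteq[t]$ such that, for all distinct $i,i'\in J$, all edges between $I_i$ in class $i$ and $I_{i'}$ in class $i'$ have colour $\chi$. Call $(\chi,J,I_1,\dots,I_R)$ a \emph{profile} of the colouring, and let $r^*$ be the number of possible profiles.

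Choose an integer $\Lambda\ge\max\{(\Delta k+1)t,e^{2\Delta}\}$, and let $C_1$ be given by Proposition~\ref{prop:gadget} for $\cQ,t,r^*,\Lambda$. Let $b$ be minimal such that $N=b^\nu\ge C_1tR\Delta n$. Then $N=O(n)$ and Setup~\ref{setup} applies. Put
\[q_0=\frac{N^{2-\alpha}}{b(N/b)^{tR}}=N^{2-\alpha-\eta-(1-\eta)tR}\qquad\text{and}\qquad p=C_1q_0\le1\,.\]
The vertices of our host $\Gamma$ are the points. For each gadget in $\cY_p$, we join all pairs of its points which lie in different sets $V_s$. Since $p|\cY|=C_1e(\cQ)N^{2-\alpha}$, with probability at least $\frac12$ the graph $\Gamma$ has $O(n^{2-2/\Delta})$ edges. An $r$-colouring of $E(\Gamma)$ gives each gadget in $\cY_p$ a profile, which we use as its colour.

\smallskip\noindent\emph{The targets.}
Fix $H_1,\dots,H_r\in\cG(\Delta,n)$, and let $\sigma$ assign a profile to each edge of $\cQ$. By the choice of $\cQ$, there is a copy of $\cQ_0$ on whose edges $\chi$ and $J$ are constant. We identify this copy with $\cQ_0$ and build $\cF_\sigma$ from $H=H_\chi$. The pinned edges are the $S_a$.

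Decompose $H$ using Lemma~\ref{lem:decomp}. Colour the clusters with $1,\dots,2\Delta+1$ so that clusters joined by a link have different colours. Let $a(u)$ be the colour of the cluster containing $u$, or $0$ if $u$ is free. Choose $\pi\colon V(H)\to J$ so that $\pi(u)\ne\pi(u')$ whenever $u\neq u'$ are at distance at most two, or lie in the same cluster and are both ends of links. This can be done greedily, since each vertex conflicts with fewer than $h$ others. The type of $u$ is $(a(u),\pi(u))$. Ends of links get rank $0$. The other vertices get ranks in $\{t,2t,\dots,\Delta kt\}$, chosen greedily so that they are distinct within each piece.

Each part $f$ gives one array. Its type $S$ is $S_a$ if $f$ is a piece of a cluster of colour $a$. If $f$ is a link, then $S$ is the edge of $\cQ_0$ containing the types of its two ends. Let $I_1,\dots,I_R$ be the sets in $\sigma(S)$. The vertices $u$ of $f$ with $\pi(u)=i$ number at most $k$, and their ranks are distinct multiples of $t$. We put them in the $i$th row, in order of rank, at positions in $I_i$. We fill all other positions with new vertices, used only in this array, and give these ranks between $-\Lambda$ and $\Lambda$ so that each row increases. The arrays of one cluster form a group, and each link forms a group on its own.

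Condition~\ref{T1} is clear. Two links with a common end have different types, because $\pi$ differs on their other ends, and the rest of~\ref{T2} is immediate. For~\ref{T3}, note that a new vertex of a link whose type lies in some $S_a$ shares its row with an end of that link, and so has non-zero rank. The target has at most $tR\Delta n\le N/C_1$ vertices, and each group has at most $2tR\log N$ vertices, so it is $C_1$-small.

We now compute $\vol(L)$ for a set $L$ of parts, writing $V(L)$ for its vertex set in $H$. Each vertex of $V(L)$ contributes a factor $N$, or $N/b$ if it lies in a cluster. In this way the label of each link inside $V(L)$ is counted twice. Each new vertex contributes $N/b$. Hence
\[\vol(L)\,q_0^{|L|}=N^{|V(L)|-\eta|V(L)^*|-\eta\lambda(V(L))}\prod_{f\in L}N^{(1-\eta)(tR-v(f))}q_0=N^{\psi(L)}\,.\]
Since $\psi(f)\ge1$ for each part and $\Lambda\ge e^{2\Delta}$, Lemma~\ref{lem:decomp}\ref{dec:psi} shows that $\cF_\sigma$ is $q_0$-balanced.

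\smallskip\noindent\emph{Conclusion.}
By Proposition~\ref{prop:gadget}, with probability at least $1-\exp(-N^{2-\alpha})$, for every colouring of $\Gamma$ some $\cF_\sigma$ has an embedding with the profiles prescribed by $\sigma$. The ends $u,u'$ of any edge of $H_\chi$ lie in a common array, in distinct rows $\pi(u),\pi(u')\in J$, at positions in $I_{\pi(u)}$ and $I_{\pi(u')}$. So we obtain a copy of $H_\chi$ in colour $\chi$. There are at most $n^{r\Delta n}$ lists, and $2-\alpha\ge\frac43$. Thus $\Gamma$ is $r$-partition universal with probability $1-o(1)$.
\end{proof}

\section{Stable containers: The proof of Lemma~\ref{lem:cont}}\label{sec:cont}

Apart from its last paragraph, this proof follows the argument of Campos and Samotij~\cite{CS}.

\begin{proof}[Proof of Lemma~\ref{lem:cont}]
Let $h(A)=\Prob(A\cup V_q\in\cI)$. For $A\in\cI$ we have $h(A)\ge(1-q)^{|V|}\ge e^{-2q|V|}$. Define
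\[U(I_0)=\big\{x\in V:h(I_0\cup\{x\})\ge(1-\delta)h(I_0)\big\}\,.\]
Given $I\in\cI$, choose $I_0\subseteq I$ maximal subject to $h(I_0)\le(1-\delta)^{|I_0|}$. Then $|I_0|\le2q|V|/\delta$, and maximality gives $I\subseteq U(I_0)$.

Now fix $I_0\in\cI$ and write $U=U(I_0)$. Let $X$ be distributed as $V_q$ conditioned on $I_0\cup V_q\in\cI$. Each $x\in U$ has $\Prob(x\in X)=qh(I_0\cup\{x\})/h(I_0)\ge(1-\delta)q$. Expose the elements of $U$ in turn, and let $q_x$ be the conditional probability that $x\in X$ at the moment when $x$ is exposed. As $\cI$ is closed under subsets, $q_x\le q$. By convexity, the relative entropy of $\mathrm{Bernoulli}(q_x)$ with respect to $\mathrm{Bernoulli}(q)$ is at most $(1-q_x/q)\log\frac1{1-q}\le2(q-q_x)$. By the chain rule, the relative entropy of $X\cap U$ with respect to $U_q$ is at most $2\delta q|U|$. It is also at least $-\log\Prob(U_q\in\cI)$, since $X\cap U$ always lies in $\cI$. Hence $\Prob(U_q\in\cI)\ge e^{-2\delta q|V|}$.

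Choose $U'\subseteq U$ to maximise $e^{\eps q|U'|}\Prob(U'_q\in\cI)$. Comparison with its subsets shows that $U'$ is stable. Comparison with $U$ gives $\eps q|U\setminus U'|\le2\delta q|V|$.
\end{proof}

\section{Random placements: The proof of Lemma~\ref{lem:place}}\label{sec:place}

We first use Ramsey's theorem to find a dense subset of a product space which encodes gadgets of the right colours. We then choose the values of the variables in a bounded number of rounds, guided by the hypergraph version of dependent random choice due to Conlon, Fox and Sudakov~\cite{CFS}. We begin with the form of this method that we need.

Let $\Omega^1,\dots,\Omega^\ell$ be finite non-empty sets. An \emph{$(i,d)$-pattern} is a list of between $1$ and $d$ sequences of $i-1$ symbols each, in which a symbol may be repeated, but only in the same position. An \emph{assignment} gives each symbol in position $j$ a value in $\Omega^j$. Given sets $A_j\subseteq\Omega^1\times\dots\times\Omega^j$, an assignment is \emph{$\beta$-dangerous} if it puts all the sequences in $A_{i-1}$, but fewer than $\beta|\Omega^i|$ elements of $\Omega^i$ extend all of them to members of~$A_i$.

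\begin{lemma}\label{lem:DRC}
For all $\ell,d,m\in\nats$ and $\delta>0$ there is $K_1$ such that the following holds for every $\beta>0$. If $A_\ell\subseteq\Omega^1\times\dots\times\Omega^\ell$ has density at least $\delta$, then there are non-empty sets $A_{\ell-1},\dots,A_0$ such that for each $i\in[\ell]$ and each $(i,d)$-pattern, the $\beta$-dangerous assignments have density at most $K_1\beta^m$.
\end{lemma}
\begin{proof}
Let $\Pi$ bound the number of patterns up to renaming of symbols. Set $\delta_\ell=\delta$ and $\delta_{i-1}=\delta_i^m/2$. Given $A_i$ of density at least $\delta_i$, sample $m$ elements of $\Omega^i$ independently and uniformly. Let $A_{i-1}$ consist of the sequences which every sample extends to a member of $A_i$. By convexity, its density $X$ has $\Exp X\ge\delta_i^m$. Let $Y$ be the sum, over all $(i,d)$-patterns, of the density of dangerous assignments. If the sequences of an assignment have fewer than $\beta|\Omega^i|$ common extensions, then they all lie in $A_{i-1}$ with probability at most $\beta^m$. So $\Exp Y\le\Pi\beta^m$, and some outcome has $X-\delta_{i-1}Y/(\Pi\beta^m)\ge\delta_{i-1}$. For this outcome $X\ge\delta_{i-1}$ and $Y\le\Pi\beta^m/\delta_{i-1}$. We may take $K_1=\Pi/\delta_0$.
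\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:place}]
In this proof, \emph{bounded} means bounded in terms of $\cQ,t,r,\Lambda$ only.

\smallskip\noindent\emph{Choosing $\sigma$.}
Let $M$ be a large bounded integer, and consider $x=(x_{j,a})$ with $x_{j,a}\in\Omega_j$ for all slots $j$ and all $a\in[M]$. Take $S\in E(\cQ)$ and $a\in[M]$. For each slot $j\ne S$ of a vertex of $S$, take indices $a_{j,1}<\dots<a_{j,t}$ in $[M]$. These choices define a gadget of type $S$, whose point $y_{s,i}$ has $S$-coordinate $x_{S,a}$ and $j$-coordinate $x_{j,a_{j,i}}$ for each other slot $j$ of $s$. We say that $x$ \emph{generates} this gadget. As $\cQ$ is linear, each $j\ne S$ is a slot of at most one vertex of $S$. So for uniformly random $x$ and fixed indices, the gadget is uniform among those of type $S$.

There are boundedly many choices of type and indices. Hence, for a suitable $\gamma$, with probability at least $\frac12$ no generated gadget is missed by $U$. In this case, colour each choice by some $\chi$ such that its gadget $y$ has $(y,\chi)\in U$. Theorem~\ref{thm:product} gives a set of $2\Lambda+1$ indices for each slot, on which the colour depends only on the type. One choice of these index sets and of the resulting map $\sigma\colon E(\cQ)\to[r]$ occurs with probability at least $\delta$, where $1/\delta$ is bounded. Rename the chosen indices of each slot $-\Lambda,\dots,\Lambda$, in order.

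Call a pair $(j,a)$ with $j$ a slot and $|a|\le\Lambda$ a \emph{layer}, and let $\ell$ be the number of layers. We have found a set $A\subseteq\prod_{(j,a)}\Omega_j$ of density at least $\delta$, such that every gadget $y$ of type $S$ generated by a member of $A$ has $(y,\sigma(S))\in U$.

\smallskip\noindent\emph{Tuples and stems.}
Now fix a target. Put the label of each group of type $S$ in layer $(S,0)$, and every other variable $(u,j)$ in layer $(j,\rk(u))$. Consider an array $f=(u_{s,i})$ of type $S$. For $j\ne S$, the variable $(u_{s,i},j)$ lies in layer $(j,\rk(u_{s,i}))$; this holds also if it is a label, because then $u_{s,i}$ lies in two groups and has rank $0$. Since $\cQ$ is linear and ranks increase along rows, the variables of $f$ lie in distinct layers. Moreover, if their values extend to a member of $A$, then this member generates $\phi(f)$.

Call the layers $(S,0)$ with $S$ pinned the \emph{pinned layers}, and order the layers so that these come first. By~\ref{T3}, the variables in pinned layers are exactly the pinned labels, and all arrays in a group have the same pinned variables. We extend the variables of each array $f$ to a \emph{tuple} $\bar f$ with one variable in each layer. In a missing pinned layer we use a new variable, shared by the group of $f$, which we also call pinned. In any other missing layer we use a new variable which belongs to $f$ alone.

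A \emph{stem} of a variable $v$ is the sequence of variables preceding $v$ in a tuple containing $v$. Let $d=tR\Lambda+1$. An unpinned variable lies in at most $d$ tuples. A pinned variable lies in the tuples of at most $\Lambda+1\le d$ groups, and has one stem for each of these groups. So the stems of a variable in the $i$th layer form an $(i,d)$-pattern.

Let $\An(f)$ be the smallest set of variables which contains those of $\bar f$ and contains the stems of each of its members. Stems lie in earlier layers, so $|\An(f)|\le\kappa_1$ for a bounded $\kappa_1$. Each unpinned variable lies in boundedly many sets $\An(f)$, since all variables in later layers are unpinned too.

Say that two groups are adjacent if they share a vertex. Tuples can share a variable only if their groups are at distance at most two. So any tuple meeting $\An(f)$ belongs to a group within distance $2\ell+2$ of the group of $f$. Call arrays $f$ and $f'$ \emph{equivalent} if some bijection $\An(f)\to\An(f')$ preserves layers and stems and fixes each pinned variable. Each group is adjacent to at most $\Lambda$ others and has at most $\ell$ pinned variables. Therefore, for any pinned variable $v$, the arrays $f$ with $v\in\An(f)$ lie in boundedly many groups and fall into boundedly many equivalence classes.

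\smallskip\noindent\emph{The random process.}
Let $\beta>0$ be small in terms of $\zeta$ and all bounded quantities. Let $\Omega^i$ be the set of possible values in the $i$th layer. Apply Lemma~\ref{lem:DRC} with $A_\ell=A$ and $m=d\ell+1$, noting that $K_1$ is bounded.

Give each variable an independent \emph{seed}, uniform in $(0,1]$, and process the layers in order. The \emph{candidates} for a variable $v$ in the $i$th layer are the elements of $\Omega^i$ which extend the values of all its stems to members of $A_i$. If there are at least $\beta|\Omega^i|$ candidates, then $v$ takes a uniformly random one. Otherwise $v$ \emph{fails}, and takes a uniformly random value in $\Omega^i$. The choice is made from the seed of $v$ by a fixed rule. In either case,
\begin{equation}\label{eq:spread}
 \text{given all previously used seeds, each value of $v$ has probability at most }1/(\beta|\Omega^i|)\,.
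\end{equation}

Let $\cD_f$ be the event that some variable in $\An(f)$ fails. If $\cD_f$ does not occur, then the value of $\bar f$ lies in $A$. If it does occur, consider a failing variable in $\An(f)$ whose layer $i$ is earliest. The last variable of each of its stems did not fail, so all its stems have values in $A_{i-1}$. (For $i=1$ this holds because $A_0$ is non-empty.) These values form a dangerous assignment to at most $d\ell$ variables. By~\eqref{eq:spread},
\[\Prob(\cD_f)\le\kappa_1\beta^{-d\ell}K_1\beta^m=\kappa_1K_1\beta\,.\]

\smallskip\noindent\emph{Fixing the pinned variables.}
Let $\cE_f$ be the event that the conditional probability of $\cD_f$, given the seeds of the pinned variables, exceeds $\zeta$. By Markov's inequality $\Prob(\cE_f)\le\kappa_1K_1\beta/\zeta$. This event depends only on the pinned seeds in $\An(f)$, and equivalent arrays give the same event. We keep one such event for each equivalence class.

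For each pinned type, list its groups in decreasing order of their number of vertices. Cut the list into \emph{batches} of $\lceil\beta^2b\rceil$ consecutive groups, the last possibly shorter. For any two groups in a batch, consider the event that their labels get the same value. By~\eqref{eq:spread}, the events of this kind involving a given label have total probability at most $\beta$.

Each event of either kind depends on at most $2\kappa_1$ seeds. The events depending on a given seed have total probability at most a bounded multiple of $\beta/\zeta+\beta$. Since $\beta$ is small, Lemma~\ref{lem:LLL} lets us fix the pinned seeds so that none of these events occurs. We let $\phi$ be the random placement produced by the remaining seeds.

A given value is now taken by at most one label in each batch. A group outside the first batch has at most as many vertices as the average group in the preceding batch. So the groups of one pinned type whose labels take a given value have in total at most
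\begin{equation}\label{eq:load}
 \frac N{C_0b}+\frac{N/C_0}{\beta^2b}\le\frac{2N}{C_0\beta^2b}
\end{equation}
vertices.

\smallskip\noindent\emph{Checking the properties.}
Join $f$ and $f'$ if $\An(f)$ and $\An(f')$ share an unpinned variable. This is a dependency graph of bounded degree, which gives~\ref{R1} with a $\kappa$ that does not depend on $\zeta$. Property~\ref{R2} holds because $\cE_f$ does not occur. Property~\ref{R4}, with $K_0=\beta^{-\ell}$, follows from~\eqref{eq:spread}.

For~\ref{R3}, let $u'\ne u$ have the same type $s$ as $u$. At most $tR\Lambda$ such vertices share an array with $u$. For each of these, the $s$-coordinates of $\phi(u)$ and $\phi(u')$ agree with probability at most $1/(\beta N^{2/3})$. Any other $u'$ shares no unpinned variable with $u$. For each slot $j$ of $s$ such that $(u,j)$ and $(u',j)$ are not both pinned, we apply~\eqref{eq:spread} to the later of these two variables. At most one slot of $s$ is pinned. If both variables in that slot are pinned, then $\Prob(\phi(u)=\phi(u'))\le\beta^{-\ell}b/N$, and the probability is zero unless their values agree. In all other cases it is at most $\beta^{-\ell}/N$. By~\eqref{eq:load}, the sum in~\ref{R3} is at most
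\[\frac{tR\Lambda}{\beta N^{2/3}}+\frac{2\beta^{-\ell-2}}{C_0}+\frac{\beta^{-\ell}}{C_0}\,.\]
The existence of a $C_0$-small target implies $N\ge C_0$, so this is at most $\zeta$ for large $C_0$.
\end{proof}

\section{Planting a copy: The proof of Lemma~\ref{lem:plant}}\label{sec:plant}

We add the elements $\xi_f$ to a random subset of $U$ one at a time. If a step creates a member of $\cW$, we find a connected set $L$ of added elements which is responsible. Moving all but one of them into the random set leaves a single element which cannot be added. Stability implies that such elements are rare.

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
Let $X=U_q$ be independent of $\xi$. For $T\subseteq F$, let $\cA(T)$ be the event that $T$ is clean and $X\cup\xi(T)\in\cI$, and put $z(T)=\Prob(\cA(T))$. Then $z(\emptyset)>0$. We prove by induction on $|T|$ that
\begin{equation}\label{eq:ind}
 z(T)\ge\tfrac12z(T\setminus\{f\})\qquad\text{for all }f\in T\,.
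\end{equation}
This gives $z(F)>0$, which implies the lemma.

Fix $T$ and $f$, and let $T'=T\setminus\{f\}$. Adjacency and connectivity refer to the dependency graph. For $L\subseteq T$ containing $f$, let $T_L$ be the set of members of $T$ which are neither in $L$ nor adjacent to $L$. Then $(\xi_g)_{g\in L}$ is independent of $X$ and $(\xi_g)_{g\in T_L}$ together. The induction hypothesis gives
\begin{equation}\label{eq:ratio}
 2^{-|F|}z(\emptyset)\le z(T_L)\le2^{(\kappa+1)|L|}z(T')\,.
\end{equation}
In particular, by~\ref{P1}, the probability that $\cA(T')$ holds but $T$ is not clean is at most
\begin{equation}\label{eq:unclean}
 \sum_{g\in T}\Prob(\cB_{f,g})\,z(T_{\{f,g\}})\le\tfrac14z(T')\,.
\end{equation}

For connected $L\subseteq T$ containing $f$, let $\cD(L)$ be the following event. The set $L\cup T_L$ is clean, $X\cup\xi(L\cup T_L)$ contains a member of $\cW$, and every member $W$ of $\cW$ which it contains satisfies $\xi(L)\subseteq W\setminus X$.

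\begin{claim}\label{cl:fragment}
If $\cA(T')$ holds and $T$ is clean, but $\cA(T)$ fails, then some $\cD(L)$ occurs.
\end{claim}
\begin{proof}
Choose a minimal connected $L\subseteq T$ containing $f$ such that $X\cup\xi(L\cup T_L)\notin\cI$. There is such a set, because the component $L$ of $f$ in $T$ has $L\cup T_L=T$. Let $W\in\cW$ lie in $X\cup\xi(L\cup T_L)$, and let $L''=\{g\in L:\xi_g\in W\setminus X\}$. We have $f\in L''$, as otherwise $W\subseteq X\cup\xi(T')$. Let $L'$ be the component of $f$ in $L''$. Both $L''\setminus L'$ and $T_L$ are contained in $T_{L'}$, so $W\subseteq X\cup\xi(L'\cup T_{L'})$. By minimality $L'=L$, and so $L''=L$.
\end{proof}

Fix $L$, and let $g\in L$ be given by~\ref{P4}. Write $w=w_g$, and let $B$ be the set of possible values of $\xi_g$ in $U$, so that $|B|\le w$. Write $\cA=\cA(T_L)$ and $Y=X\cup\xi(T_L)$. Call $y\in B$ \emph{blocked} if $Y\cup\{y\}\notin\cI$.

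\begin{claim}\label{cl:blocked}
Conditioned on $\cA$, the expected number of blocked elements is at most $2\sqrt\eps\,w$.
\end{claim}
\begin{proof}
The event that $\cA$ holds and $y$ is not blocked does not depend on whether $y\in X$. Its intersection with $\{y\in X\}$ is $\cA\cap\{y\in X\}$. So $\Prob(y\in X\mid\cA)=q\,\Prob(y\text{ is not blocked}\mid\cA)$. The expectation we want is therefore $|B|-\mu/q$, where $\mu=\Exp\big[|X\cap B|\bigm|\cA\big]$.

The event $\cA^*=\{X\setminus B\in\cI\}$ contains $\cA$ and is independent of $X\cap B$. By stability, \eqref{eq:ratio} and~\ref{P3}, we have $\Prob(\cA^*)\le e^{\eps qw}z(\emptyset)\le e^{2\eps qw}\Prob(\cA)$. For $s>0$, Jensen's inequality gives
\[e^{-s\mu}\le\Exp\big[e^{-s|X\cap B|}\bigm|\cA\big]\le\frac{\Prob(\cA^*)}{\Prob(\cA)}\,\Exp\,e^{-s|X\cap B|}\le\exp\Big(2\eps qw-q|B|\big(s-\tfrac{s^2}2\big)\Big)\,.\]
Hence $|B|-\mu/q\le s|B|/2+2\eps w/s$. Now take $s=2\sqrt\eps$.
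\end{proof}

For each blocked $y$, choose $W_y\in\cW$ inside $Y\cup\{y\}$, as a function of $Y$ and $y$. Let $\cD'(L)$ be the event that $\cA$ holds, $\xi_g$ is a blocked element of $B$, and $\xi(L)\subseteq W_{\xi_g}$. Conditioning on $X$ and $(\xi_{g'})_{g'\in T_L}$, and using~\ref{P4} and Claim~\ref{cl:blocked}, we obtain
\[\Prob(\cD'(L))\le z(T_L)\cdot2\sqrt\eps\,w\cdot\frac Kw(\eps q)^{|L|-1}\,.\]

We now compare $\cD(L)$ with $\cD'(L)$. Fix $\xi$, suppose that $X$ satisfies $\cD(L)$, and let $X'=X\cup\xi(L\setminus\{g\})$. By~\ref{P2}, and since $\xi(L)$ is disjoint from $X$, we obtain $X'$ by adding $|L|-1$ new elements of $U$ to $X$. So the map $X\mapsto X'$ is injective, and multiplies probabilities by $(q/(1-q))^{|L|-1}\ge q^{|L|-1}$.

The set $X'\cup\xi(T_L)$ does not contain $\xi_g$, and adding $\xi_g$ to it gives $X\cup\xi(L\cup T_L)$. The latter set contains a member of $\cW$, and each member it contains includes all of $\xi(L)$. It follows that $X'\cup\xi(T_L)\in\cI$, and that $X'$ satisfies $\cD'(L)$. Therefore
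\[\Prob(\cD(L))\le q^{1-|L|}\,\Prob(\cD'(L))\le2K\sqrt\eps\,\eps^{|L|-1}z(T_L)\,.\]

At most $\kappa^{2(l-1)}$ connected sets of size $l$ contain $f$. By~\eqref{eq:ratio} and the choice of $\eps$,
\[\sum_L\Prob(\cD(L))\le2^{\kappa+2}K\sqrt\eps\,z(T')\sum_{l\ge1}\big(\kappa^22^{\kappa+1}\eps\big)^{l-1}\le\tfrac14z(T')\,.\]
Together with~\eqref{eq:unclean} and Claim~\ref{cl:fragment}, this proves~\eqref{eq:ind}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} P.~Allen and J.~B\"ottcher, \emph{Partition universality for graphs of bounded degeneracy and degree}, arXiv:2211.15819.

\bibitem{ABL} P.~Allen, J.~B\"ottcher and A.~Liebenau, \emph{Universality for graphs of bounded degeneracy}, arXiv:2309.05468.

\bibitem{AC} N.~Alon and M.~Capalbo, \emph{Optimal universal graphs with deterministic embedding}, Proc. 19th ACM--SIAM Symposium on Discrete Algorithms (2008).

\bibitem{ACKRRS} N.~Alon, M.~Capalbo, Y.~Kohayakawa, V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, \emph{Universality and tolerance}, Proc. 41st IEEE Symposium on Foundations of Computer Science (2000).

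\bibitem{AS} N.~Alon and J.~Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{Beck} J.~Beck, \emph{On size Ramsey number of paths, trees, and circuits.~I}, J. Graph Theory \textbf{7} (1983).

\bibitem{CC} M.~Campos and X.~Cheng, \emph{Containers meets Park--Pham}, arXiv:2612.07914.

\bibitem{CDMM} M.~Campos, G.~Dahia, J.~P.~Marciano and G.~O.~Mota, \emph{Size-Ramsey for bounded-degree graphs via containers}, arXiv:2612.15401.

\bibitem{CS} M.~Campos and W.~Samotij, \emph{Towards an optimal hypergraph container lemma}, arXiv:2408.06617.

\bibitem{CFS} D.~Conlon, J.~Fox and B.~Sudakov, \emph{Ramsey numbers of sparse hypergraphs}, Random Structures Algorithms \textbf{35} (2009).

\bibitem{CNT} D.~Conlon, R.~Nenadov and M.~Truji\'c, \emph{The size-Ramsey number of cubic graphs}, Bull. London Math. Soc. \textbf{54} (2022).

\bibitem{DP} N.~Dragani\'c and K.~Petrova, \emph{Size-Ramsey numbers of graphs with maximum degree three}, arXiv:2207.05048.

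\bibitem{EFRS} P.~Erd\H{o}s, R.~J.~Faudree, C.~C.~Rousseau and R.~H.~Schelp, \emph{The size Ramsey number}, Period. Math. Hungar. \textbf{9} (1978).

\bibitem{FP} J.~Friedman and N.~Pippenger, \emph{Expanding graphs contain all small trees}, Combinatorica \textbf{7} (1987).

\bibitem{GRS} R.~L.~Graham, B.~L.~Rothschild and J.~H.~Spencer, \emph{Ramsey theory}, 2nd ed., Wiley, 1990.

\bibitem{HJKMR} J.~Han, M.~Jenssen, Y.~Kohayakawa, G.~O.~Mota and B.~Roberts, \emph{The multicolour size-Ramsey number of powers of paths}, J. Combin. Theory Ser. B \textbf{145} (2020).

\bibitem{KRSS} Y.~Kohayakawa, V.~R\"odl, M.~Schacht and E.~Szemer\'edi, \emph{Sparse partition universal graphs for graphs of bounded degree}, Adv. Math. \textbf{226} (2011).

\bibitem{NS} R.~Nenadov and A.~Steger, \emph{A short proof of the random Ramsey theorem}, Combin. Probab. Comput. \textbf{25} (2016).

\bibitem{NR} J.~Ne\v{s}et\v{r}il and V.~R\"odl, \emph{Strong Ramsey theorems for Steiner systems}, Trans. Amer. Math. Soc. \textbf{303} (1987).

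\bibitem{PP} J.~Park and H.~T.~Pham, \emph{A proof of the Kahn--Kalai conjecture}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{RR} V.~R\"odl and A.~Ruci\'nski, \emph{Threshold functions for Ramsey properties}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem{RS} V.~R\"odl and E.~Szemer\'edi, \emph{On size Ramsey numbers of graphs with bounded degree}, Combinatorica \textbf{20} (2000).

\bibitem{Tik} K.~Tikhomirov, \emph{On bounded degree graphs with large size-Ramsey numbers}, Combinatorica \textbf{44} (2024).

\end{thebibliography}

\end{document}
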